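\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\Syn}{\mathrm{Syn}}
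\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Resolution property for prismatic $F$-gauges via logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

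\begin{document}

\begin{abstract}
For a finite extension $K/\bQ_p$, we prove that the syntomification of $\cO_K$ has the resolution property: every coherent prismatic $F$-gauge over $\cO_K$ is a quotient of a vector bundle. There is no restriction on $p$, on the ramification of $K$, or on the Hodge--Tate weights. Moreover, the category of perfect $F$-gauges is the bounded derived category of vector bundles, so integral syntomic cohomology is computed by Yoneda extensions. The proof rests on a vanishing theorem: tensoring with an integral form of the logarithm sheaf of $\bG_m$ removes all syntomic cohomology in degrees at least $2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\bQ_p$. By a theorem of Raynaud \cite[Th\'eor\`eme 3.1.1]{BBM}, every commutative finite flat $p$-group scheme over $\cO_K$ embeds into a $p$-divisible group. This reduces many torsion questions of integral $p$-adic Hodge theory in weights $0$ and $1$ to torsion-free ones. In arbitrary weights, the coefficients of the theory are the prismatic $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Dri,Bha}. They are the quasi-coherent complexes on a formal stack $\cS=\cO_K^{\Syn}$, the \textit{syntomification} of $\cO_K$. We will be concerned with three categories.
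\begin{itemize}
\item[(1)] The category $\Perf(\cS)$ of perfect complexes. It contains the cohomology of every smooth proper formal scheme over $\cO_K$.
\item[(2)] The abelian category $\Coh(\cS)$ of coherent sheaves, which is the heart of a bounded $t$-structure on $\Perf(\cS)$. It has an exact \'etale realization $T$ with values in finitely generated $\bZ_p$-representations of $G_K$.
\item[(3)] The exact category $\Vect(\cS)$ of vector bundles. Those of Hodge--Tate weights $0$ and $1$ correspond to $p$-divisible groups, see \cite{GL,GM}.
\end{itemize}
The relation with Galois representations is given by the following theorem, which builds on the work of Bhatt and Scholze \cite{BS23}.

\begin{theorem}\label{thm:lattices}(\cite[\S 6.6]{Bha} for $K=\bQ_p$; \cite{GL,Pen} in general)
Every $G_K$-stable $\bZ_p$-lattice in a crystalline representation is the \'etale realization of a reflexive coherent sheaf on $\cS$.
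\end{theorem}

The stack $\cS$ has a regular chart of dimension three, so reflexivity does not imply local freeness. Nor does Theorem \ref{thm:lattices} say anything about torsion sheaves, many of which have zero \'etale realization. The analogue of Raynaud's theorem is therefore a separate problem.

\begin{question}\label{q:main}
Is every coherent sheaf on $\cS$ a quotient of a vector bundle?
\end{question}

For the sheaves that correspond to finite flat group schemes \cite{MM}, the answer is Raynaud's theorem. For unramified $K$ and weights in $[0,p-2]$, one can instead work with Fontaine--Laffaille modules \cite{TVX}. As far as we know, the question was open outside such ranges of small weights, even for $K=\bQ_p$. Our main result answers it.

\begin{theorem}\label{thm:main}
Let $K$ be any finite extension of $\bQ_p$. Every coherent sheaf $\cF$ on $\cS=\cO_K^{\Syn}$ admits a resolution
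$$0\to \cV_3\to\cV_2\to\cV_1\to\cV_0\to\cF\to 0$$
by vector bundles on $\cS$.
\end{theorem}

The resolution is allowed to have a larger range of weights than $\cF$. We do not prove that the range can be preserved.

\subsection{The vanishing theorem}
The main difficulty is to pass from two sheaves that are quotients of vector bundles to an extension of one by the other. The obstruction lies in $H^2(\cS,-)$, which does not vanish in general. A similar obstruction in Galois cohomology is the central issue in the construction of crystalline lifts by Emerton and Gee \cite{EG}. We remove it by increasing the rank. Write $\cO\{1\}$ for the Breuil--Kisin twist.

\begin{theorem}\label{thm:vanishing-intro}
There are vector bundles $\cO=\cA_0\subset\cA_1\subset\cA_2\subset\cdots$ on $\cS$ with $\cA_N/\cA_{N-1}\simeq\cO\{-N\}$ such that, for every coherent sheaf $\cF$,
$$H^i(\cS,\cF\otimes\cA_N)=0\quad\text{for all } i\ge 2\text{ and } N\gg 0 .$$
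\end{theorem}

See Theorem \ref{thm:vanishing} for an explicit bound on $N$. For a uniformizer $\varpi$, the bundle $\cA_1$ is the Kummer extension of the unit $1+\varpi$. The colimit $\cA$ of the $\cA_N$ should be viewed as the algebra of functions on the torsor of unipotent paths from $1$ to $1+\varpi$ in $\bG_m$. It has two properties. First, modulo $\varpi$ on the Hodge--Tate locus, it agrees with the $F$-gauge of the closed immersion $\Spec k\to\Spf\cO_K$, where $k$ is the residue field. This lets us compute the cohomology of $\cF\otimes\cA$ over $k$. Second, its graded pieces are increasingly negative twists, and these eventually have no syntomic cohomology. Thus $\cA$ can be replaced by some $\cA_N$.

We define $\cA$ by a bar construction. This follows the approach of Chen and Beilinson to unipotent fundamental groups, for which we refer to \cite[\S 3]{DG}. A closely related group scheme over the prismatization was studied by Drinfeld \cite{Dri2}. Computing syntomic cohomology relative to a coordinate is the method of Liu--Wang \cite{LW} and Antieau--Krause--Nikolaus \cite{AKN}. Theorem \ref{thm:vanishing-intro} obtains the resulting drop in cohomological dimension with a vector bundle of finite rank.

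\subsection{Applications.}
The two theorems together determine the derived category.

\begin{corollary}\label{cor:derived}
The natural functors $\cD^b(\Vect(\cS))\to\cD^b(\Coh(\cS))\to\Perf(\cS)$ are equivalences.
\end{corollary}

In particular, the $F$-gauge of a smooth proper formal scheme over $\cO_K$ is represented by a bounded complex of vector bundles. The syntomic cohomology groups $H^i(\cS,\cF)$ are the Yoneda groups $\Ext^i_{\Coh(\cS)}(\cO,\cF)$. Finally, by Theorems \ref{thm:lattices} and \ref{thm:main}, every lattice in a crystalline representation is a quotient of the \'etale realization of a vector bundle.

\subsection{Conventions.}
\begin{itemize}
\item[1.] We fix a uniformizer $\varpi$ with Eisenstein polynomial $E(z)$. We put $W=W(k)$ and $\fS=W[[z]]$, with $\varphi(z)=z^p$.
\item[2.] Tensor products, pullbacks, colimits and quotients of complexes are derived and completed. Cotangent complexes are $p$-completed. Complexes are indexed cohomologically.
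\item[3.] The degree $i$ component of a graded object $M$ is denoted by $M^i$.
\end{itemize}

\section{Preliminaries}

\subsection{$F$-gauges}
We recall the description of $F$-gauges by quasi-syntomic descent from \cite[\S\S 5.5, 6.1]{Bha}; see also \cite{GL,GM}. Let $R$ be a quasiregular semiperfectoid ring with initial prism $(\Prism_R,I)$. Consider the Rees algebra of the Nygaard filtration
$$\cR(R)=\bigoplus_{i\in\bZ}\Fil^i_\cN\Prism_R\cdot t^{-i},\qquad \deg t=-1 .$$
A \textit{gauge} over $R$ is a graded complex $M$ of $\cR(R)$-modules with $(p,I)$-complete components. It gives two complexes of $\Prism_R$-modules. The first, $j_{dR}^*M$, is the completed degree zero part of $M[1/t]$. The second, $j_{HT}^*M$, is the completed degree zero part of the base change along the filtered Frobenius $\cR(R)\to\bigoplus_{i\in\bZ}I^it^{-i}$. An \textit{$F$-gauge} is a gauge with an identification of these two complexes. We denote their common value by $M_\Prism$. There are maps
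$$\can\colon M^i\to M_\Prism,\qquad \varphi_i\colon M^i\to I^i\otimes M_\Prism ,$$
both compatible with $t$. The first is linear and the second is $\varphi$-semilinear.

Let $R^0$ be the $p$-completion of $\cO_K[\varpi^{1/p^\infty}]$, which is perfectoid. Let $R^\bullet$ be the $p$-completed \v Cech nerve of the quasi-syntomic cover $\cO_K\to R^0$. Each $R^n$ is $p$-torsion-free and quasiregular semiperfectoid. There are compatible maps $R^n\to k$, and the kernel of $R^n/p\to k$ consists of nilpotent elements.

An object $M$ of $\cD(\cS)$ is a cartesian system of $F$-gauges $M(R^n)$. Tensor products and colimits are computed on each $R^n$, and
\begin{equation}\label{eq:cohomology}
R\Gamma(\cS,M)=\Tot\,\fib\big(M(R^\bullet)^0\xrightarrow{\ \varphi_0-\can\ }M_\Prism(R^\bullet)\big).
\end{equation}
Cartesian systems of gauges are the complexes on the filtered prismatization $\cN=\cO_K^{\cN}$. Cartesian systems of complete $\Prism_{R^n}$-complexes are the complexes on the prismatization $\Sigma=\cO_K^{\Prism}$. The functors $j_{dR}^*$ and $j_{HT}^*$ come from two disjoint open immersions $\Sigma\to\cN$, and $\cS$ is obtained by gluing their images.

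Let $\cZ\subset\cN$ be the divisor $t=0$. Its preimage $\cZ^\circ\subset\Sigma$ under $j_{HT}$ is the Hodge--Tate divisor $I=0$. Since $\gr^0_\cN\Prism_R=R$, both $\cZ$ and $\cZ^\circ$ are stacks over $\cO_K$.

\subsection{Coherent sheaves}\label{ss:coherent}
The Breuil--Kisin prism $(\fS,(E))$ gives a flat cover $\Spf(\fR)/\bG_m\to\cN$, where
$$\fR=\fS[u,t]/(ut-E),\qquad \deg u=1 .$$
We call it the \textit{chart}. The ring $\fR$ is regular, and its unique maximal homogeneous ideal $\fm=(p,z,u,t)$ has height three. The preimages of $j_{dR}$ and $j_{HT}$ are the loci $t\ne0$ and $u\ne 0$.

The map $(R^0)^\cN\to\cN$ factors through the chart. Each vertex $R^0\to R^n$ thus gives a map $\fR\to\cR(R^n)$, and this map is faithfully flat. The composite $\fR\to\cR(R^0)\to\cR(k)$ identifies $\cR(k)$ with $\fR/z$, up to a Frobenius twist on $W$ that we suppress. We write $g\colon k^{\Syn}\to\cS$ for the natural map, and use the same letter for its base changes.

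A perfect complex $\cF$ on $\cS$ is \textit{coherent} if its pullback $M(\cF)$ to the chart is a module in cohomological degree zero \cite[\S\S 5.5, 6.6]{Bha}. The functor $M$ from $\Coh(\cS)$ to finitely generated graded $\fR$-modules is exact and faithful. Hence $\Coh(\cS)$ is noetherian. The modules $\cF(R^n)=M(\cF)\otimes_\fR\cR(R^n)$ are discrete. By \eqref{eq:cohomology}, a global section of $\cF$ is therefore an element $m\in\cF(R^0)^0$ such that $\varphi_0(m)=\can(m)$ and the two pullbacks of $m$ to $R^1$ agree.

A coherent sheaf $\cF$ is a vector bundle exactly when $M(\cF)$ is free. We call $\cF$ \textit{reflexive} or \textit{torsion} if $M(\cF)$ is so. The module $M(\cO\{-j\})$ is free on a generator of degree $j$.

\begin{lemma}\label{lem:torsion}
A torsion coherent sheaf $\cF$ on $\cS$ is killed by a power of $p$.
\end{lemma}
\begin{proof}
For $K=\bQ_p$, compare \cite[\S 6.7]{Bha}. Put $M=M(\cF)$ and $\fM=M[1/u]^0$. This is a finitely generated torsion $\fS$-module, and the gluing datum gives $M[1/t]^0\simeq\varphi^*\fM$. Inverting $E=ut$, we get $\varphi^*\fM[1/E]\simeq\fM[1/E]$. Thus $\fM$ is a torsion Breuil--Kisin module, so it is killed by some $p^m$ by \cite[Proposition 4.3]{BMS1}. Then $u$ and $t$ act nilpotently on $p^mM$. Now apply Lemma \ref{lem:no-horizontal} to $p^m\cF$.
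\end{proof}

\subsection{\'Etale realization}
Perfect complexes of $\Prism[1/I]^\wedge_p$-modules with a Frobenius isomorphism on the prismatic site of $\cO_K$ are equivalent to lisse $\bZ_p$-complexes on $\Spec K$ \cite[Corollary 3.7]{BS23}. Applying this equivalence to $\cF_\Prism[1/I]^\wedge_p$ defines the \'etale realization $T$, which is $t$-exact and symmetric monoidal.

There is a section $v_1\in H^0(\cS,\cO\{p-1\}/p)$ that equals $u^pt$ on the chart, up to a unit \cite[\S 6.2]{Bha}. On $\Sigma$, the elements $p$ and $v_1$ generate the ideal $(p,I)$. We recall a standard fact together with its proof.

\begin{lemma}\label{lem:invert}
If $\cG\in\Coh(\cS)$ is killed by $p$, then
$$\colim_{v_1}\,H^0(\cS,\cG\{n(p-1)\})\simeq T(\cG)^{G_K}.$$
\end{lemma}
\begin{proof}
In $\cR(R^n)/p$, the ideal $I$ is generated by $(ut)^p$. So inverting $v_1$ is the same as inverting $I$. It makes $t$ invertible, and hence makes $\can$ an isomorphism. Filtered colimits commute with the equalizer that describes $H^0$. The left-hand side is therefore the group of $\varphi$-invariant elements of $\cG_\Prism(R^0)[1/I]$ whose two pullbacks to $R^1$ agree. This is $T(\cG)^{G_K}$ by the equivalence above.
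\end{proof}

\subsection{$F$-gauges of geometric origin}
For a $p$-complete animated $\cO_K$-algebra $B$, let $\cH(B)$ be the $\mathbb E_\infty$-algebra in $\cD(\cS)$ whose value on $R^n$ is the Rees construction of the Nygaard filtered derived prismatic cohomology of $B\otimes_{\cO_K}R^n$. The definition extends to formal schemes and stacks by descent.

\begin{remark}\label{rem:H}
We use the following standard properties; see \cite[\S\S 12, 15]{BS22} and \cite[\S\S 5, 7, 9]{BL}.
\begin{itemize}
\item[(1)] (K\"unneth formula) The functor $B\mapsto \cH(B)$ preserves pushouts, and $\cH(\cO_K)=\cO$.
\item[(2)] One has $\gr^0_\cN\Prism_{B\otimes R^n}=B\otimes R^n$. Thus $\cH(B)|_\cZ$ is an algebra over $B\otimes_{\cO_K}\cO_\cZ$, naturally in $B$.
\item[(3)] If $B$ is smooth, then $\cH(B)(R^0)/(t,u)\simeq\bigoplus_i\Omega^i_{B\otimes R^0/R^0}[-i]$, with $\Omega^i$ in graded degree $i$. This is linear over $B\otimes R^0$.
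\item[(4)] The powers of the syntomic first Chern class $c$ give an isomorphism
$$\bigoplus_{i\ge0}\cO\{-i\}[-2i]\simeq\cH(B\bG_m).$$
The Hodge realization of $c$ is induced by $d\log\colon\bG_m\to\Omega^1$, up to sign.
\end{itemize}
\end{remark}

\subsection{Weights}

\begin{definition}
An object $M\in\cD(\cS)$ has \textit{weights $\ge a$} if $t\colon M(R^n)^{i+1}\to M(R^n)^i$ is an isomorphism for all $n$ and all $i<a$.
\end{definition}

\begin{remark}\label{rem:weights}
This condition is stable under shifts, extensions and colimits. If $M$ has weights $\ge a$, then $\can\colon M(R^n)^i\to M_\Prism(R^n)$ is an isomorphism for $i\le a$, and $M\{-j\}$ has weights $\ge a+j$. Every coherent sheaf $\cF$ has weights $\ge a$ for some $a$. Indeed, choose a finite graded free resolution of $M(\cF)$, and let $a$ be the least degree of a generator.
\end{remark}

The next lemma is a version with coefficients of the vanishing of $\bZ_p(i)$ for $i<0$. The proof is the usual contraction argument for Frobenius; compare \cite[\S 5]{AMMN}.

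\begin{lemma}\label{lem:negative}
If $M\in\cD(\cS)$ has weights $\ge1$, then $R\Gamma(\cS,M)=0$.
\end{lemma}
\begin{proof}
We show that $\varphi_0-\can$ is an isomorphism on each $R^n$. The maps $M^1\xrightarrow{t}M^0\xrightarrow{\can}M_\Prism$ are isomorphisms. Hence $\psi=\varphi_0\circ\can^{-1}$ factors through a $\varphi$-semilinear map $M_\Prism\to I\otimes M_\Prism$, namely the one given by $\varphi_1$.

By $p$-completeness, it suffices to prove that $\psi-1$ is invertible modulo $p$. Filter $M_\Prism/p$ by $F^r=I^r\otimes M_\Prism/p$ for $r\ge0$. This filtration is complete. Since $\varphi^*I=I^p$ modulo $p$, the map $\psi$ refines to a filtered map
$$F^r\to F^{pr+1}\to F^{r+1}.$$
So $\psi$ vanishes on the associated graded, and $\psi-1$ is an isomorphism.
\end{proof}

\section{The logarithm $F$-gauge}

\subsection{Construction}
Put $B=\cO_K\langle x^{\pm1}\rangle$. The $F$-gauge $\cH(B)$ is not perfect. We first isolate the part of it spanned by $1$ and $d\log x$.

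\begin{construction}\label{cons:C}
Let $P=\cH(B\bG_m)$, with the augmentation $P\to\cO$ given by the base point. Define an $\mathbb E_\infty$-algebra
$$C=\cO\otimes_P\cO .$$
By Remark \ref{rem:H}(4), the $P$-module $\cO$ is the cofiber of $c\colon P\{-1\}[-2]\to P$. The class $c$ is trivialized at the base point. Therefore
$$C\simeq\cO\oplus\cO\{-1\}[-1],$$
where the first summand is the unit. Writing $\bG_m$ as the self-intersection of the base point of $B\bG_m$ gives a map of $\mathbb E_\infty$-algebras $C\to\cH(B)$. On the second summand, this map is the difference of the two resulting trivializations of $c$ on $\bG_m$. Its Hodge realization is thus $\pm\, d\log x$.
\end{construction}

\begin{construction}\label{cons:A}
Evaluation at $x=1$ and at $x=1+\varpi$ gives two augmentations $C\to\cH(B)\to\cO$. Using one on each side, define
$$\cA=\cO\otimes_C\cO .$$
This is the geometric realization of the bar complex $[n]\mapsto C^{\otimes n}$. Let $\cA_N$ be the realization of its $N$-skeleton. Then $\cA_0=\cO$, $\cA=\colim_N\cA_N$, and
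$$\cA_N/\cA_{N-1}\simeq(C/\cO)^{\otimes N}[N]\simeq\cO\{-N\}.$$
In particular, $\cA_N$ is a vector bundle of rank $N+1$, and the dual map $\cA_N^\vee\to\cO$ is surjective.
\end{construction}

\subsection{Restriction to the Hodge--Tate locus}
The two sections used above intersect in $\Spec k$, because $\varpi$ is a uniformizer. This has the following consequence.

\begin{lemma}\label{lem:A-mod-pi}
There is an isomorphism $(\cA|_\cZ)/\varpi\simeq\cH(k)|_\cZ$.
\end{lemma}
\begin{proof}
\textit{Step 1.} Remark \ref{rem:H}(2) and Construction \ref{cons:C} give a map of $\mathbb E_\infty$-algebras
\begin{equation}\label{eq:split}
B\otimes_{\cO_K}C|_\cZ\to\cH(B)|_\cZ .
\end{equation}
We claim that it is an isomorphism. This can be checked on $R^0$. There, both sides are graded complexes of $R^0[u]$-modules that vanish in negative graded degrees. By induction on the graded degree, it suffices to check the claim modulo $u$. By Remark \ref{rem:H}(3), it becomes the fact that $d\log x$ is a basis of $\Omega^1_{B/\cO_K}$.

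\textit{Step 2.} The left-hand side of \eqref{eq:split} is a coproduct of $\mathbb E_\infty$-algebras. By naturality, each of the two evaluation maps on $\cH(B)|_\cZ$ restricts to the corresponding evaluation on $B$ and to the corresponding augmentation on $C$. Since $\cO_K\otimes_B\cO_K=k$, the K\"unneth formula gives, on $\cZ$,
$$\cH(k)\simeq\cO\otimes_{\cH(B)}\cO\simeq(\cO_K\otimes_B\cO_K)\otimes_{\cO_K}(\cO\otimes_C\cO)=k\otimes_{\cO_K}\cA .$$
\end{proof}

The preimages of $\cZ$ and $\cZ^\circ$ under $g$ are $\Spec(k[u])/\bG_m$ and $\Spec k$. On the chart, pullback from $\cZ$ along $g$ is base change along $\fR/t=\cO_K[u]\to k[u]$. For $\cZ^\circ$, it is base change along $\cO_K\to k$.

\begin{lemma}\label{lem:HT}
For $\cG\in\cD(\cZ)$ and $\cG'\in\cD(\cZ^\circ)$, one has
$$R\Gamma(\cZ,\cG\otimes\cA)/\varpi\simeq(g^*\cG)^0,\qquad R\Gamma(\cZ^\circ,\cG'\otimes\cA)/\varpi\simeq g^*\cG' .$$
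In either case, if the right-hand side lies in $\cD^{\le0}$, then so does the complex $R\Gamma$ before reduction modulo $\varpi$. If moreover the right-hand side has nonzero $H^0$, then so does $R\Gamma$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:A-mod-pi}, the first complex is $R\Gamma(\cZ,\cG\otimes\cH(k))$. The value of $\cH(k)$ on $R^n$ is $\cR(R^n/\varpi)$. Hence this complex is
$$\Tot\,\big((g^*\cG)(R^\bullet/\varpi)\big)^0 .$$
Now $R^\bullet/\varpi$ is the \v Cech nerve of the quasi-syntomic cover $k\to R^0/\varpi$. By descent, the totalization is the cohomology of $g^*\cG$ on $\Spec(k[u])/\bG_m$, which is $(g^*\cG)^0$. The same proof applies to $\cZ^\circ$, after pulling back Lemma \ref{lem:A-mod-pi} along $j_{HT}$.

The remaining assertions follow from the derived Nakayama lemma. If $X$ is derived $\varpi$-complete and $X/\varpi\in\cD^{\le0}$, then $X\in\cD^{\le0}$ and $H^0(X/\varpi)=H^0(X)/\varpi H^0(X)$.
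\end{proof}

\subsection{Vanishing}

\begin{theorem}\label{thm:vanishing}
Let $N\ge0$, and let $\cF$ be a coherent sheaf of weights $\ge -N$. Then
$$R\Gamma(\cS,\cF\otimes\cA_N)\simeq R\Gamma(\cS,\cF\otimes\cA),$$
and this complex has no cohomology in degrees $\ge2$.
\end{theorem}
\begin{proof}
\textit{Step 1. Comparison.} The object $\cF\otimes(\cA/\cA_N)$ is a colimit of successive extensions of the sheaves $\cF\{-j\}$ with $j>N$. It has weights $\ge1$ by Remark \ref{rem:weights}. So Lemma \ref{lem:negative} gives the first assertion. Put $M=\cF\otimes\cA$. This object has weights $\ge-N$.

\textit{Step 2. Cohomology on $\Sigma$.} The complex $R\Gamma(\Sigma,M_\Prism)$ is the limit of the tower $R\Gamma(\Sigma,M_\Prism/I^r)$. The fibers of its transition maps are
$$R\Gamma\big(\cZ^\circ,(I^r\otimes\cF_\Prism)|_{\cZ^\circ}\otimes\cA\big).$$
Derived pullback is right $t$-exact, so these fibers lie in $\cD^{\le0}$ by Lemma \ref{lem:HT}. Thus the tower lies in $\cD^{\le0}$, and its transition maps are surjective on $H^0$. It follows that $R\Gamma(\Sigma,M_\Prism)\in\cD^{\le0}$.

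\textit{Step 3. Cohomology on $\cN$.} Put $X^i=\Tot M(R^\bullet)^i$. The cofiber of $t\colon X^{i+1}\to X^i$ is $R\Gamma(\cZ,\cG_i\otimes\cA)$, where $\cG_i$ is $\cF|_\cZ$ with its grading shifted by $i$. This cofiber lies in $\cD^{\le0}$ by Lemma \ref{lem:HT}. Hence $X^i\in\cD^{\le1}$ implies $X^{i+1}\in\cD^{\le1}$. By the bound on the weights, $X^{-N}\simeq R\Gamma(\Sigma,M_\Prism)$. Step 2 and induction on $i$ now give $X^0\in\cD^{\le1}$.

\textit{Step 4.} By \eqref{eq:cohomology}, the complex $R\Gamma(\cS,M)$ is the fiber of a map from $X^0\in\cD^{\le1}$ to $R\Gamma(\Sigma,M_\Prism)\in\cD^{\le0}$. Therefore it lies in $\cD^{\le1}$.
\end{proof}

This proves Theorem \ref{thm:vanishing-intro}. We will use it in the following form. From now on, $\Ext$ groups of sheaves are taken in $\cD(\cS)$.

\begin{corollary}\label{cor:efface}
Let $\cV$ be a vector bundle and $\cF$ a coherent sheaf on $\cS$. There is a surjection of vector bundles $\cV'\to\cV$ such that $\Ext^i(\cV',\cF)=0$ for all $i\ge2$.
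\end{corollary}
\begin{proof}
Take $\cV'=\cV\otimes\cA_N^\vee$ with $N\gg0$, and apply Theorem \ref{thm:vanishing} to $\cV^\vee\otimes\cF$.
\end{proof}

\section{Resolution property}

We call a coherent sheaf on $\cS$ \textit{resolvable} if it is a quotient of a vector bundle. We first reduce Theorem \ref{thm:main} to finding one nonzero map from a vector bundle to each nonzero sheaf. Then we construct such maps, according to the support of the sheaf.

\subsection{Extensions}

\begin{lemma}\label{lem:extensions}
Let $0\to\cF'\to\cF\to\cF''\to0$ be exact in $\Coh(\cS)$. If $\cF'$ and $\cF''$ are resolvable, then so is $\cF$.
\end{lemma}
\begin{proof}
Choose surjections $\cV'\to\cF'$ and $\cV''\to\cF''$ from vector bundles, and let $\cK$ be the kernel of the first. By Corollary \ref{cor:efface}, we may assume that $\Ext^2(\cV'',\cK)=0$. Then $\Ext^1(\cV'',\cV')\to\Ext^1(\cV'',\cF')$ is surjective. So the extension $\cF\times_{\cF''}\cV''$ is the pushout of an extension $\cV$ of $\cV''$ by $\cV'$. The sheaf $\cV$ is a vector bundle, and both maps $\cV\to\cF\times_{\cF''}\cV''\to\cF$ are surjective.
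\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose that every nonzero quotient of $\cF\in\Coh(\cS)$ receives a nonzero map from a vector bundle. Then $\cF$ is resolvable.
\end{corollary}
\begin{proof}
Since $\Coh(\cS)$ is noetherian, $\cF$ has a maximal resolvable subsheaf $\cF'$. If $\cF/\cF'\ne0$, it contains a nonzero resolvable subsheaf. The preimage of this subsheaf in $\cF$ is resolvable by Lemma \ref{lem:extensions}, contradicting maximality.
\end{proof}

\subsection{Sheaves at the closed point and reflexive sheaves}

\begin{lemma}\label{lem:point}
A coherent sheaf $\cF$ with $\cF_\Prism=0$ is resolvable.
\end{lemma}
\begin{proof}
The hypothesis passes to quotients. By Corollary \ref{cor:criterion}, it suffices to find a nonzero map from a vector bundle when $\cF\ne0$.

Since $M(\cF)[1/t]=0$, the kernel of $t$ on $\cF|_\cN$ is nonzero. Its restrictions along $j_{dR}$ and $j_{HT}$ vanish, so it is a subsheaf of $\cF$ on $\cS$. Replacing $\cF$ by this subsheaf, we may assume that $\cF|_\cN$ is the pushforward of a nonzero coherent sheaf $\cG$ on $\cZ$. By \eqref{eq:cohomology},
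$$R\Gamma(\cS,\cF\{n\}\otimes\cA)=R\Gamma(\cZ,\cG\{n\}\otimes\cA)\qquad\text{for all } n\in\bZ .$$
The graded module $H^0(g^*\cG)=M(\cF)/\varpi M(\cF)$ is nonzero by Nakayama's lemma. Choose $n$ so that its degree $n$ component is nonzero. By Lemma \ref{lem:HT}, the complex above has nonzero $H^0$. By Theorem \ref{thm:vanishing}, we get $H^0(\cS,\cF\{n\}\otimes\cA_N)\ne0$ for $N\gg0$. In other words, there is a nonzero map $\cA_N^\vee\{-n\}\to\cF$.
\end{proof}

The next proof is Serre's construction of vector bundles by extensions, in the form used by Schr\"oer and Vezzosi for surfaces \cite{SV}.

\begin{lemma}\label{lem:reflexive}
A reflexive coherent sheaf $\cF$ is resolvable.
\end{lemma}
\begin{proof}
The ring $\fR_\fm$ is regular of dimension three, and $M(\cF)$ is graded and reflexive. So $M(\cF)$ has projective dimension at most one and is locally free away from $\fm$. Hence there is a fiber sequence
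$$\cF^\vee\to R\mathcal Hom(\cF,\cO)\to\cQ[-1]$$
with $\cF^\vee$ and $\cQ$ coherent and $\cQ_\Prism=0$.

By Lemma \ref{lem:point}, there is a surjection $q\colon\cV\to\cQ$ from a vector bundle. By Corollary \ref{cor:efface}, we may assume that $\Ext^2(\cV,\cF^\vee)=0$. Then $q[-1]$ lifts to a map $\cV[-1]\to R\mathcal Hom(\cF,\cO)$. Its dual $\cF\to\cV^\vee[1]$ classifies an extension
$$0\to\cV^\vee\to\cE\to\cF\to0 .$$
The connecting map $\cV\to\mathcal Ext^1(\cF,\cO)=\cQ$ of this extension is $q$, up to sign. It is surjective, so $\Ext^i_\fR(M(\cE),\fR)=0$ for all $i>0$. Therefore $\cE$ is a vector bundle.
\end{proof}

\subsection{Powers of Frobenius}
We now treat sheaves killed by $p$ and $v_1$. The plan is to construct a section over $\Sigma$ and then clear its poles. For this we need a section of a vector bundle that vanishes exactly at the closed point of $\cS$. We find one over $k$, and a power of Frobenius removes the obstruction to spreading it out.

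\begin{lemma}\label{lem:section}
There are a vector bundle $\cW$ on $\cS$ and a section $s\in H^0(\cS,\cW/(p,v_1))$ with the following properties.
\begin{itemize}
\item[(1)] The restriction of $s$ to $\Sigma$ is nowhere vanishing.
\item[(2)] The coordinates of $s$ in a homogeneous basis of $M(\cW)$ lie in $\fm$.
\end{itemize}
\end{lemma}
\begin{proof}
\textit{Step 1. A section over $k$.} Choose an elliptic curve $Y/\bZ_p$ with supersingular reduction. Let $H$ be the first cohomology sheaf of the $F$-gauge of $Y_{\cO_K}$. It is a vector bundle of rank two, and $g^*H$ is the corresponding $F$-gauge of $Y_k$. Put $\cW_0=\mathcal End(H)$. The Frobenius endomorphism of $Y_{\bF_p}$ gives a global section $s_0$ of $g^*\cW_0/p$.

On the open point, $s_0$ is the action of this endomorphism on $H^1_{dR}(Y_k)$. It is nonzero, since its determinant on crystalline cohomology is $p$. At $u=t=0$, it is the action on $H^0(Y_k,\Omega^1)\oplus H^1(Y_k,\cO)$. This action is zero, because the endomorphism is inseparable and $Y_k$ is supersingular.

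\textit{Step 2. Descent.} The map $\cR(R^0)/(p,v_1)\to\cR(k)/p$ is surjective. So we can lift $s_0$ to an element $\tilde s$ of degree zero in $\cW_0(R^0)/(p,v_1)$. Let $\tilde s_0$ and $\tilde s_1$ be its two pullbacks to $R^1$. Since $s_0$ is a global section, the elements
$$\tilde s_0-\tilde s_1\in\cW_0(R^1)/(p,v_1),\qquad \varphi_0(\tilde s)-\can(\tilde s)\in(\cW_0)_\Prism(R^0)/(p,I)$$
vanish after base change to $k$. By Lemma \ref{lem:nil}, their finitely many coordinates are nilpotent.

Choose a power $q$ of $p$ such that the $q$-th powers of all these coordinates vanish. The $q$-th power map is additive on a symmetric algebra in characteristic $p$. Hence $\tilde s_0^{\,q}=\tilde s_1^{\,q}$ and $\varphi_0(\tilde s^q)=\can(\tilde s^q)$. Thus $s=\tilde s^q$ is a global section of $\cW/(p,v_1)$, where $\cW=\Sym^q\cW_0$. Its pullback to $k$ is $s_0^q$. Both required properties can be checked after this pullback, so they follow from Step 1.
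\end{proof}

\begin{lemma}\label{lem:reduced}
A nonzero coherent sheaf $\cF$ killed by $p$ and $v_1$ receives a nonzero map from a vector bundle.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:point}, we may assume that $\cF_\Prism\ne0$.

\textit{Step 1. A section over $\Sigma$.} The sheaf $\cF_\Prism$ is killed by $(p,I)$, so it is a coherent sheaf on $\cZ^\circ$. By Nakayama's lemma and Lemma \ref{lem:HT}, there is a nonzero section $\sigma$ of $\cF_\Prism\otimes\cA_\Prism$. No completion is needed to form this tensor product. Its value on each $R^n$ is therefore the increasing union of the values of $(\cF\otimes\cA_N)_\Prism$. Hence $\sigma\in H^0(\Sigma,\cG_\Prism)$, where $\cG=\cF\otimes\cA_N$ for some $N$.

\textit{Step 2. Clearing poles.} Let $R$ be $R^0$ or $R^1$, and view $\cR(R)$ as an $\fR$-algebra through the first vertex. The module $\cG(R)$ is killed by $p$ and $(ut)^p$. So the degree zero parts of $\cG(R)[1/t]$ and of $\cG(R)[1/u]$ are both equal to $\cG_\Prism(R)$. Also, every element of the kernel or cokernel of
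\begin{equation}\label{eq:localize}
\cG(R)\to\cG(R)[1/t]\oplus\cG(R)[1/u]
\end{equation}
is killed by a power of $(u,t)$. Since $\fm$ is the radical of $(p,u,t)$, every such element is killed by a power of $\fm$. By Lemma \ref{lem:section}(2), it becomes zero after tensoring with $s^{\otimes m}$ for $m\gg0$.

Apply this first to the class of $(\sigma,\sigma)$ in the cokernel of \eqref{eq:localize} for $R^0$. For large $m$, we get an element
$$\tau\in(\cG\otimes\cW^{\otimes m})(R^0)^0\qquad\text{with}\qquad\can(\tau)=\varphi_0(\tau)=\sigma\otimes s^{\otimes m}.$$
The section $\sigma\otimes s^{\otimes m}$ is defined on $\Sigma$. So the difference of the two pullbacks of $\tau$ to $R^1$ lies in the kernel of \eqref{eq:localize} tensored with $\cW^{\otimes m}$. After tensoring $\tau$ with a further power of $s$ and increasing $m$ accordingly, this difference vanishes.

Now $\tau$ is a global section of $\cF\otimes\cA_N\otimes\cW^{\otimes m}$. It is nonzero by Lemma \ref{lem:section}(1). It gives a nonzero map $(\cA_N\otimes\cW^{\otimes m})^\vee\to\cF$.
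\end{proof}

\subsection{Sheaves modulo $p$}

\begin{lemma}\label{lem:modp}
A nonzero coherent sheaf $\cF$ killed by $p$ receives a nonzero map from a vector bundle.
\end{lemma}
\begin{proof}
If $v_1\colon\cF\to\cF\{p-1\}$ has a nonzero kernel, apply Lemma \ref{lem:reduced} to this kernel. Otherwise $T(\cF)\ne0$. Let $\rho\subset T(\cF)$ be an irreducible subrepresentation.

We recall why $\rho$ is a quotient of a lattice in a crystalline representation. Wild inertia acts trivially on $\rho$. So there is a finite unramified extension $K'/K$ such that $G_{K'}$ acts through a cyclic group of order prime to $p$. An irreducible $G_{K'}$-subrepresentation of $\rho$ is given by a character $\chi\colon G_{K'}\to\bF^\times$, with $\bF$ a finite field. By Frobenius reciprocity, $\rho$ is a quotient of $\Ind_{G_{K'}}^{G_K}\chi$. After enlarging $\bF$, local class field theory lifts $\chi$ to a product of a power of a Lubin--Tate character and an unramified character. This lift is crystalline. Its induction $\Lambda$ is crystalline too, since $K'/K$ is unramified, and $\Lambda$ surjects onto $\rho$.

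By Theorem \ref{thm:lattices} and Lemma \ref{lem:reflexive}, there is a vector bundle $\cV$ such that $T(\cV)$ surjects onto $\Lambda$. The composite $T(\cV)\to\rho\to T(\cF)$ is a nonzero element of $T(\cV^\vee\otimes\cF)^{G_K}$. By Lemma \ref{lem:invert}, there is a nonzero map $\cV\{-n(p-1)\}\to\cF$ for some $n$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that every nonzero coherent sheaf $\cF$ receives a nonzero map from a vector bundle. If $\cF$ has nonzero $p$-torsion, this follows from Lemma \ref{lem:modp}.

Suppose that $\cF$ is $p$-torsion-free. The kernel and cokernel of $\cF\to\cF^{\vee\vee}$ are torsion, so they are killed by some $p^m$ by Lemma \ref{lem:torsion}. Thus the kernel is zero, and multiplication by $p^m$ is an injective map $\cF^{\vee\vee}\to\cF$. The sheaf $\cF^{\vee\vee}$ is nonzero, and it is resolvable by Lemma \ref{lem:reflexive}. This proves the claim.

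By Corollary \ref{cor:criterion}, every coherent sheaf is resolvable. Applying this three times gives an exact sequence $\cV_2\to\cV_1\to\cV_0\to\cF\to0$ with vector bundles $\cV_i$. Finitely generated graded $\fR$-modules have projective dimension at most three. Hence the kernel $\cV_3$ of $\cV_2\to\cV_1$ is a vector bundle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:derived}]
The subcategory $\Vect(\cS)\subset\Coh(\cS)$ is closed under extensions and under kernels of surjections. Every coherent sheaf has a finite resolution by its objects. Hence the first functor is an equivalence.

For the second functor we use the effaceability criterion \cite[Proposition 3.1.16]{BBD}, in its dual form. It suffices to show that each map $\cF\to\cG[i]$, with $\cF,\cG$ coherent and $i>0$, vanishes after composing with some surjection $\cF'\to\cF$. For $i=1$, take for $\cF'$ the extension classified by the map. For $i\ge2$, choose a vector bundle surjecting onto $\cF$ by Theorem \ref{thm:main}, and then apply Corollary \ref{cor:efface}.
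\end{proof}

\section{Appendix}

We prove the two facts about the cover $R^\bullet$ that were used above. For a quasiregular semiperfectoid $R^0$-algebra $R$, the filtered Frobenius identifies $\cR(R)/t$ with the Rees algebra of the conjugate filtration \cite[Theorem 12.2]{BS22}. Together with the Hodge--Tate comparison, this gives
\begin{equation}\label{eq:conjugate}
\cR(R)/t\simeq\bigoplus_{i\ge0}\Fil_i^{\mathrm{conj}}(\Prism_R/I)\,u^i,\qquad \cR(R)/(t,u)\simeq\bigoplus_{i\ge0}\Gamma^i_R\big(L_{R/R^0}[-1]\big).
\end{equation}
In degree one, there is a natural isomorphism $\gr^1_\cN\Prism_R\simeq L_{R/\bZ_p}[-1]$. Under it, reduction modulo $u$ is the natural map to $L_{R/R^0}[-1]$; see \cite[\S 5.5]{BL}.

\subsection{Nilpotence}

\begin{lemma}\label{lem:nil}
Let $R=R^n$. The kernels of
$$\Prism_R/(p,I)\to k\qquad\text{and}\qquad\cR(R)/(p,v_1)\to\cR(k)/p=k[u,t]/(ut)$$
consist of nilpotent elements.
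\end{lemma}
\begin{proof}
Let $\Prism_R/(p,I)\to\kappa$ be a map to a perfect field. It lifts to a map of $\delta$-rings $\Prism_R\to W(\kappa)$, which sends $I$ into $(p)$ and so is a map of prisms. As $\Prism_R$ is the initial prism over $R$, this map is determined by the induced map $R\to\kappa$. The latter factors through $k$, so the map of prisms factors through $\Prism_k=W$. Thus the first kernel lies in every prime ideal.

Let $y$ be an element of the second kernel. After inverting $t$, the second map becomes
$$(\Prism_R/(p,I))[t^{\pm1}]\to k[t^{\pm1}].$$
So $y$ is nilpotent after inverting $t$. Next, the graded pieces of the conjugate filtration are $p$-torsion-free, because $R$ is $p$-torsion-free and $L_{R/R^0}[-1]$ is a finite free $R$-module. By \eqref{eq:conjugate}, the ring $\cR(R)/(p,t)$ therefore embeds in $(\Prism_R/(p,I))[u]$, compatibly with the maps to $k[u]$. So $y$ is nilpotent modulo $t$ as well. Hence $y$ lies in every prime ideal.
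\end{proof}

\subsection{Sheaves supported on $u=t=0$}

\begin{lemma}\label{lem:no-horizontal}
Let $\cF\in\Coh(\cS)$. If $u$ and $t$ act nilpotently on $M=M(\cF)$, then $\cF$ is killed by a power of $p$.
\end{lemma}
\begin{proof}
Let $d_0,d_1\colon\fR\to\cR(R^1)$ be the maps given by the two vertices, and put $u_i=d_i(u)$. Regard $R^1$ as an $R^0$-algebra through the vertex that defines $d_0$. Then $L_{R^1/R^0}$ is the base change of $L_{R^0/\cO_K}$ along the other vertex.

The element $u$ is a basis of $L_{R^0/\bZ_p}[-1]$. The map $L_{R^0/\bZ_p}\to L_{R^0/\cO_K}$ is an isomorphism after inverting $p$, since $L_{\cO_K/\bZ_p}$ is killed by a power of $p$. Thus $u_1$ is a basis of $L_{R^1/R^0}[-1][1/p]$. By \eqref{eq:conjugate},
$$A:=\big(\cR(R^1)/(t,u_0)\big)[1/p]=R^1[1/p][u_1]$$
is a polynomial ring over a nonzero ring.

The descent datum gives an isomorphism of ordinary tensor products $M\otimes_{\fR,d_0}A\simeq M\otimes_{\fR,d_1}A$. The left-hand side is the base change of the $K$-vector space $(M/(u,t)M)[1/p]$, so it is a free $A$-module. The right-hand side is killed by a power of $u_1$. Hence both are zero, and $(M/(u,t)M)[1/p]=0$. Since $u$ and $t$ act nilpotently, $M[1/p]=0$. As $M$ is finitely generated, it is killed by a power of $p$.
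\end{proof}

\end{document}
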